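\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremL}{Theorem}
\renewcommand{\thetheoremL}{\Alph{theoremL}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bk}{\mathbf k}
\newcommand{\bA}{\mathbf A}
\newcommand{\bG}{\mathbf G}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Large fluctuations over dense sets]{Large fluctuations of a random multiplicative function over an arbitrary dense set}
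\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a Steinhaus random multiplicative function. We prove that for every set $\cA\subseteq\mathbb N$ of positive upper logarithmic density, almost surely $\sum_{n\le x,\,n\in\cA}f(n)$ is not $O(\sqrt x)$. No arithmetic structure is assumed. The case $\cA=\mathbb N$ is Harper's solution of a problem of Hal\'asz.

We also determine the optimal exponent. There is an absolute constant $0<\kappa<\frac14$ such that, for every such $\cA$ and every $\eps>0$, almost surely
\[
\limsup_{x\to\infty}\frac{\big|\sum_{n\le x,\,n\in\cA}f(n)\big|}{\sqrt x\,(\log\log x)^{\kappa-\eps}}=\infty,
\]
while for a suitable set of density one the sum is almost surely $O(\sqrt x(\log\log x)^{\kappa+\eps})$. Here $\kappa=(1-\gamma)/2$, where $\gamma$ is the persistence exponent of a Brownian motion below a quenched Brownian wall.
\end{abstract}

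\maketitle

\section{Introduction}

Random multiplicative functions were proposed by Wintner \cite{Wintner} as a model for the M\"obius function. We work with the complex version, which models Dirichlet characters.

\begin{definition}
A \emph{Steinhaus random multiplicative function} is a completely multiplicative function $f$ whose values at the primes are independent and uniformly distributed on the unit circle. For $\cA\subseteq\mathbb N$ we write
\[
S_\cA(x)=\sum_{n\le x,\ n\in\cA}f(n).
\]
\end{definition}

Hal\'asz asked whether $S_{\mathbb N}(x)=O(\sqrt x)$ almost surely. This is delicate because at any given $x$ the sum is typically of size only $\sqrt x/(\log\log x)^{1/4}$, as Harper \cite{HarperLow} discovered. Harper \cite{HarperLarge} answered the question negatively, by finding fluctuations of size $\sqrt x(\log\log x)^{1/4-o(1)}$. After work of Lau, Tenenbaum and Wu \cite{LTW} and Caich \cite{Caich}, the exponent $\frac14$ was shown to be sharp by Durkan and Pearce-Crump \cite{DPC} and by Verreault \cite{Verreault}. See also \cite{BI} for a self-normalized law in the Rademacher model.

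Proper subsets have been studied in two situations.
\begin{itemize}
\item[(i)] The equation $n_1n_2=n_3n_4$ has few non-trivial solutions in $\cA$, possibly after pruning. Then the criterion of Soundararajan and Xu \cite{SX} gives a central limit theorem. Shala \cite{Shala} built on it a general framework for large fluctuations, covering short intervals and, extending \cite{KSX}, polynomial values. However, a central limit theorem with the usual normalization forces $\cA$ to have density zero \cite{XuEscape}.
\item[(ii)] The sum can be related to an Euler product. Examples are integers with a large prime factor \cite{Mastro}, rough integers \cite{XuRough}, and intervals that are only slightly short \cite{HSX}.
\end{itemize}
A general dense set falls under neither heading, and the problem of how the cancellation depends on the set or weight was raised by Xu \cite{XuRough}. As far as we know, the lower bounds in the literature that hold for all dense sets are moment inequalities in the spirit of \cite{Helson,BS}, which lose a power of $\log x$. In this paper we answer Hal\'asz's question for every dense set, and we find the least exponent of $\log\log x$ that can occur.

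\subsection{The exponent}
Let $W$ and $B$ be independent standard Brownian motions. Mallein and Mi\l o\'s \cite{MM}, motivated by branching random walks in a random environment, proved that there is a constant $\gamma>\frac12$ such that almost surely
\begin{equation}\label{eq:gamma}
\PP\big(B_r\le 1+W_r\text{ for all }r\le b\ \big|\ W\big)=b^{-\gamma+o(1)}\qquad(b\to\infty).
\end{equation}
We put
\[
\kappa=\frac{1-\gamma}2 .
\]

\subsection{Main results}

\begin{theoremL}\label{thm:A}
Let $\cA\subseteq\mathbb N$ satisfy
$\limsup_{x\to\infty}\frac1{\log x}\sum_{n\le x,\,n\in\cA}\frac1n>0$.
Then almost surely, for every $\eps>0$,
\[
\limsup_{x\to\infty}\frac{|S_\cA(x)|}{\sqrt x\,(\log\log x)^{\kappa-\eps}}=\infty .
\]
\end{theoremL}

\begin{theoremL}\label{thm:B}
There is a deterministic set $\cA\subseteq\mathbb N$ of natural density one such that almost surely, for every $\eps>0$,
\[
S_\cA(x)\ll_{f,\eps}\sqrt x\,(\log\log x)^{\kappa+\eps}.
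\]
\end{theoremL}

\begin{theoremL}\label{thm:C}
We have $\gamma<1$. Consequently $0<\kappa<\frac14$.
\end{theoremL}

By Theorems \ref{thm:A} and \ref{thm:C}, the bound $S_\cA(x)=O(\sqrt x)$ has probability zero for every dense set. By Theorem \ref{thm:B}, Harper's exponent $\frac14$ is not the smallest one. In fact the largest values of the full sum come, up to a term of lower order, from a fixed set of integers of density zero, namely the complement of the set in Theorem \ref{thm:B}.

\begin{remark}
We do not know a closed form for $\gamma$. The proof of Theorem \ref{thm:A} uses that $S_\cA(x)$ is an analytic polynomial in the $f(p)$ with non-negative coefficients. We make no claim about the Rademacher model or about general complex weights.
\end{remark}

\section{Overview of the proofs}

\subsection{Where the exponent comes from}
This subsection is heuristic. Let $t=\log\log x$. In Harper's work \cite{HarperLow} the typical size of $|S_{\mathbb N}(x)|^2/x$ is a ballot probability $t^{-1/2}$. It is the probability that the logarithm of a random Euler product, which is a random walk under the natural tilted measure, stays below a barrier for $t$ steps.

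This walk splits into two independent parts of equal variance. One records how many prime factors $n$ has at each scale, and the other is noise coming from $f$. When we sum over all integers both parts may help the walk to stay low, and the dominant integers have an unusual anatomy. A dense set may omit those integers, but it must contain typical ones. For a typical integer the first part is a frozen Brownian path, and the ballot probability drops to $t^{-\gamma}$. Varying $x$ gives $e^{ct}$ essentially independent samples, hence a Gaussian gain of $\sqrt t$. This suggests fluctuations of size $\sqrt x\,t^{(1-\gamma)/2}$.

\subsection{Almost sure lower bound}
We condition on all primes outside a set $\cP$ of large primes. The part of a short sum near $e^u$ that is linear in $(f(P))_{P\in\cP}$ then has a coefficient vector $\bA(u)$. For a general set we cannot compute the norms or inner products of these vectors. We argue by duality instead, as in the solution of Littlewood's conjecture in \cite{MPS}.

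In Section \ref{sec:frame} we construct a function $G$, not analytic in the $f(p)$, which obeys a barrier, has mean square at most $t^{\gamma+o(1)}$, and has almost the same analytic Fourier coefficients as a normalized Euler product. It gives nearly orthogonal vectors $\bG(u)$ with $\E\langle\bA(u),\bG(u)\rangle$ bounded away from zero.

The key step is to show that this inner product is concentrated, although we know almost nothing about $\bA(u)$. Its monomials $f(m)\overline{f(n)}$ all have $m\approx n$, so its variance is controlled by its dependence on the conjugates $\overline{f(p)}$ alone. Since $\bA(u)$ is analytic, that dependence falls entirely on the explicit vector $\bG(u)$; see Lemma \ref{lem:dbar}. It follows that many of the $\bA(u)$ are well separated, and a Sudakov minoration completes the proof.

\subsection{Almost sure upper bound}
We keep only the integers whose prime factors are typically distributed. The Dirichlet series of this set has normalized mean square at most $t^{-\gamma+o(1)}$ on the critical line. We pass from this to an almost sure bound by the method of \cite{LTW,Caich,DPC,Verreault}, using Doob's inequality in the vector-valued form employed by Verreault.

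\section{Auxiliary Results}

\subsection{Number theory results}\label{sec:layers}
Let $\cQ$ be a set of primes with $\sum_{p\notin\cQ}1/p\le C_0$. Implied constants and $o(1)$ terms may depend on $C_0$, but not otherwise on $\cQ$. Put $y_0=1$, and let $y_j$ be the largest element of $\cQ$ with $\sum_{p\in\cQ,\,p\le y_j}1/p\le j$. Define the \emph{layers} and their sums by
\[
\cQ_j=\cQ\cap(y_{j-1},y_j],\qquad \xi_j=\xi_j(f)=\sum_{p\in\cQ_j}\frac{f(p)}{\sqrt p},
\]
and let $\cF_s$ be generated by the $f(p)$ with $p\in\cQ_1\cup\dots\cup\cQ_s$. By Mertens' estimate,
\begin{equation}\label{eq:layers}
\log p\asymp e^j\quad(p\in\cQ_j),\qquad \sum_{p\in\cQ_j}\frac1p=1+O\Big(\frac1{y_{j-1}}\Big).
\end{equation}
Let $\nu$ be the multiplicative function with $\nu(p^k)=1/k!$. Then $\exp(\xi_1+\dots+\xi_s)$ is the sum of $\nu(n)f(n)/\sqrt n$ over the $n$ composed of primes in the first $s$ layers.

The functions $f(m)\overline{f(n)}$ with $(m,n)=1$ form an orthonormal basis of $L^2$. We call $\log(m/n)$ the \emph{degree} of such a monomial, and we write $\Pi$ for the orthogonal projection onto the closed span of the $f(m)$. For real $\tau$, the function $f^\tau(n)=f(n)n^{i\tau}$ has the same law as $f$. Replacing $f$ by $f^\tau$ multiplies a monomial of degree $d$ by $e^{i\tau d}$.

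\begin{lemma}\label{lem:mean}
Let $T\ge1$ and $d\mu(\tau)=T^{-1}(1+\tau^2/T^2)^{-1}d\tau$. For finitely supported $(c_p)$,
\[
\int\Big|\sum_pc_p\,p^{-1/2\pm i\tau}\Big|^2d\mu(\tau)\ll\sum_p\frac{|c_p|^2}{\log p}.
\]
\end{lemma}

\begin{proof}
By Gallagher's lemma \cite{Gallagher}, the Lebesgue integral over any unit interval is
\[
\ll\int\Big|\sum_{v<\log p\le v+1}\frac{|c_p|}{\sqrt p}\Big|^2dv .
\]
Apply Cauchy--Schwarz with $\sum_{v<\log p\le v+1}(\log p)/p\ll1$, and sum over unit intervals.
\end{proof}

\subsection{Probability results}
Comparing power series gives the sub-Gaussian bound
\begin{equation}\label{eq:subg}
\E\exp\Big(2\Re\sum_p\lambda_pf(p)\Big)\le\exp\Big(\sum_p|\lambda_p|^2\Big).
\end{equation}
Let $b\ge3$ be an integer and let $X$ be a sum of $L\le b$ consecutive $\xi_j$. Since $|X|\cos(\pi/b)\le\max_{\zeta^b=1}\Re(\zeta X)$, we deduce that
\begin{equation}\label{eq:abs}
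\E e^{2\lambda|X|}\ll b\,e^{\lambda^2L}\qquad(1\le\lambda\le2).
\end{equation}

We shall use three results from the literature.

\begin{prop}[{\cite[Theorems 1.1 and 1.5]{MM}}]\label{prop:MM}
Let $c\in\mathbb R$, and let $1\le g(b)\le b^{o(1)}$. Then almost surely
\[
\PP\big(W_r+B_r\le g(b)+cr^{2/5}\text{ for all }r\le b\ \big|\ W\big)=b^{-\gamma+o(1)}.
\]
\end{prop}

\begin{lemma}[Quantile coupling, \cite{KMT,MZ}]\label{lem:KMT}
Fix a law with mean one, variance one and a finite exponential moment. Let $\Sigma_n$ have the law of a sum of $n$ independent copies, realized as the quantile transform of a standard normal variable $Z$. Then $\Sigma_n=n+\sqrt nZ+O(1+Z^2)$ whenever $|Z|\le c\sqrt n$, where $c>0$ depends only on the law.
\end{lemma}

\begin{lemma}[Maurey--Pisier, \cite{Pisier}]\label{lem:pisier}
If $H$ is a smooth function on a torus $(\mathbb R/2\pi\mathbb Z)^n$ and $q\ge2$, then $\|H-\E H\|_q\ll\sqrt q\,\big\||\nabla H|\big\|_q$, uniformly in $n$.
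\end{lemma}

The last inequality is usually stated for Gaussian variables. It transfers to the torus because a uniform angle is a Lipschitz function of a Gaussian.

\begin{lemma}\label{lem:sudakov}
Let $\mathcal T\subset\mathbb C^n$ consist of $M\ge2$ points at mutual Euclidean distance at least $\rho$, all of whose coordinates have modulus at most $\rho/\sqrt{\log M}$. Let $\zeta_1,\dots,\zeta_n$ be independent and uniform on the unit circle. Then for $0<\delta<\frac12$,
\[
\PP\Big(\max_{a\in\mathcal T}\Big|\sum_ia_i\zeta_i\Big|\le\delta\rho\sqrt{\log M}\Big)\ll\frac1{\log(1/\delta)}.
\]
\end{lemma}

\begin{proof}
Call the maximum $H$. Insert independent random signs and condition on the $\zeta_i$. Talagrand's minoration \cite{Talagrand} says that a Bernoulli process indexed by $M$ real vectors, $\rho$-separated and with coordinates bounded by $\beta$, has expected maximum $\gg\min(\rho\sqrt{\log M},\rho^2/\beta)$. Apply it to the vectors $(\Re a_i\zeta_i,\Im a_i\zeta_i)_i\in\mathbb R^{2n}$. That expected maximum is at most the sum of the expected maxima for the real and imaginary halves, so $\E H\gg\rho\sqrt{\log M}$.

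Ullrich \cite{Ullrich} proved that $\exp\E\log H\gg\E H$ whenever $H$ is the norm of a Steinhaus sum in a complex Banach space. Since $\E\log^+(H/\E H)\le1$, this gives $\E\log^-(H/\E H)\ll1$. Now use Markov's inequality.
\end{proof}

The next lemma is what allows us to treat an arbitrary set. It is a form of Douglas's formula for the Dirichlet integral, and plays the role of an $L^2$ estimate for $\bar\partial$. Let $f'$ be an independent copy of $f$, let $f_{(p)}$ be $f$ with $f(p)$ replaced by $f'(p)$, and put
\[
\nabla_pH=\frac{H(f)-H(f_{(p)})}{f(p)-f'(p)}.
\]
Inner products are linear in the first variable.

\begin{lemma}\label{lem:dbar}
Let $A$ and $H$ be smooth functions of finitely many $f(p)$ with values in a Hilbert space, and suppose that $A$ is a polynomial in the $f(p)$ (without conjugates). Write $\langle A,H\rangle=\sum_{(m,n)=1}c(m,n)f(m)\overline{f(n)}$. Then
\[
\sum_{(m,n)=1}|c(m,n)|^2\log n\le\E\sum_p|\langle A,\nabla_pH\rangle|^2\log p .
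\]
\end{lemma}

\begin{proof}
Fix $p$ and all other variables. Put $z=f(p)$ and $w=f'(p)$, and write $Y(z)=\langle A(z),H(z)\rangle=\sum_{j\in\mathbb Z}Y_jz^j$. Then
\[
\frac{Y(z)-Y(w)}{z-w}=\Big\langle\frac{A(z)-A(w)}{z-w},H(w)\Big\rangle+\frac{\langle A(z),H(z)-H(w)\rangle}{z-w}.
\]
The first term on the right is a polynomial in $z$, and the second has modulus $|\langle A,\nabla_pH\rangle|$. The part of the left side involving negative powers of $z$ is
\[
-\sum_{j\ge1}Y_{-j}\sum_{l=1}^jz^{-l}w^{l-j-1}.
\]
Its mean square over $z$ and $w$ is $\sum_{j\ge1}j|Y_{-j}|^2$, which is therefore at most the mean square of $\langle A,\nabla_pH\rangle$. Average over the other variables, multiply by $\log p$, and sum over $p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
Let $q(W)$ be the probability in \eqref{eq:gamma}. By the reflection principle, $\E q\asymp b^{-1/2}$. If $h$ lies in the Cameron--Martin space and $\alpha>1$, the Cameron--Martin formula and H\"older's inequality give
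\[
q(W+h)\le q(W)^{1/\alpha}\exp\Big(\frac{\|h\|^2}{2(\alpha-1)}\Big).
\]
Thus $\Lambda=\sqrt{-2\log q}$ satisfies $\Lambda(W)^2\le\alpha\Lambda(W+h)^2+\frac\alpha{\alpha-1}\|h\|^2$. Optimizing in $\alpha$ gives $\Lambda(W)\le\Lambda(W+h)+\|h\|$. By Gaussian concentration, $\Lambda$ lies more than $r$ below its median with probability at most $e^{-r^2/2}$. The median is $(1+o(1))\sqrt{2\gamma\log b}$ by \eqref{eq:gamma}.

Suppose that $\gamma\ge1$. Then for each fixed $0<\beta<1$,
\[
\PP(q\ge b^{-\beta})\le b^{-(1-\sqrt\beta)^2+o(1)},\qquad\text{and}\qquad \beta+(1-\sqrt\beta)^2=\tfrac12+2\big(\sqrt\beta-\tfrac12\big)^2.
\]
Fix a small $\eps>0$ and let $\mathcal W=\{W:q(W)\ge b^{-1/4-\eps}\}$. Cutting $[\frac14+\eps,\frac34]$ into finitely many short ranges of $\beta$, we find that $\E[q\,1_{W\notin\mathcal W}]=o(b^{-1/2})$. The event $B\le1+W$ is invariant under $(W,B)\mapsto(-B,-W)$, so
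\[
\PP\big(W\in\mathcal W,\ -B\in\mathcal W,\ B\le1+W\text{ on }[0,b]\big)\gg b^{-1/2}.
\]
Markov's inequality gives $\PP(\mathcal W)\ll b^{-1/4+\eps}$. Let $W',B'$ be further independent copies. Two applications of Cauchy--Schwarz yield
\begin{equation}\label{eq:cone}
\PP\big(\max(B,B')\le1+\min(W,W')\text{ on }[0,b]\big)\gg\frac{b^{-2}}{\PP(\mathcal W)^4}\gg b^{-1-4\eps}.
\end{equation}

Brownian motion in $\mathbb R^4$, started inside an open convex cone, stays there up to time $b$ with probability $\asymp b^{-\theta/2}$. Here $\theta>0$ and $\theta(\theta+2)$ is the least Dirichlet eigenvalue of the spherical section of the cone \cite{BanSm}. The cone $\{x_1<x_3,\ x_2<x_4\}$ has $\theta=2$, by independence. The cone in \eqref{eq:cone} is $\{\max(x_1,x_2)<\min(x_3,x_4)\}$. It lies inside the former cone and misses a non-empty open part of it, so it has $\theta>2$ by strict monotonicity of the eigenvalue. This contradicts \eqref{eq:cone} for small $\eps$. \qed

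\section{General Framework}\label{sec:frame}

In this section $b$ is a large integer, $a=\lceil(\log b)^{100}\rceil$, and $o(1)$ refers to $b\to\infty$. Note that $\log y_a\ge b^3$. Fix integers
\[
a=s_0<s_1<\dots<s_I=b,\qquad L_i:=s_i-s_{i-1}\asymp s_i^{2/3},
\]
so that $i\ll s_i^{1/3}$. We call the intervals $(s_{i-1},s_i]$ \emph{blocks}. For $x=(x_j)_{a<j\le b}\in\mathbb C^{b-a}$ and $\bk\in\mathbb Z_{\ge0}^I$, put
\[
X_i=\sum_{s_{i-1}<j\le s_i}x_j,\qquad F_\bk(x)=\prod_{i\le I}e^{-L_i/2}\frac{X_i^{k_i}}{k_i!},\qquad F(x)=\sum_\bk F_\bk(x)=\prod_{a<j\le b}e^{x_j-1/2}.
\]
Write $[w]=\sqrt{1+|w|^2}$. Our walk is defined by $R_a=0$ and, for integers $s_{i-1}<s\le s_i$,
\[
R_s(x)=2\sum_{l<i}[X_l]+2\Big[\sum_{s_{i-1}<j\le s}x_j\Big]-2(s-a).
\]
Our barrier is $h(s)=\frac32a^{2/5}-s^{2/5}$.

\subsection{The Gaussian model}
Let $z=(z_j)_{a<j\le b}$ consist of independent standard complex Gaussians, and let $\xi=(\xi_j)_{a<j\le b}$. Call a function of $x$ \emph{radial} if it is unchanged when the coordinates in any one block are multiplied by a common number of modulus one. The laws of $z$ and $\xi$ are invariant under these rotations. Hence, for either vector and any bounded radial $U$,
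\begin{equation}\label{eq:radial}
\E\,UF_\bk\overline{F_{\bk'}}=0\qquad(\bk\ne\bk').
\end{equation}
We have $\E|F_\bk(z)|^2=\pi(\bk):=\prod_ie^{-L_i}L_i^{k_i}/k_i!$, a product of Poisson weights. Let $\PP_\bk$ be the law of $z$ tilted by $|F_\bk|^2/\pi(\bk)$, with expectation $\E_\bk$.

\begin{lemma}\label{lem:quenched}
There is a set $\cK=\cK_b\subseteq\{0,\dots,2b\}^I$ with $\pi(\cK)=1-o(1)$ such that, uniformly for $\bk\in\cK$,
\begin{align}
\PP_\bk\big(R_{s_i}\le h(s_i)-s_i^{3/8}\text{ for all }i\big)&\ge b^{-\gamma-o(1)},\label{eq:low}\\
\PP_\bk\big(R_{s_i}\le 3a+s_i^{2/5}\text{ for all }i\big)&\le b^{-\gamma+o(1)}.\label{eq:high}
\end{align}
\end{lemma}

\begin{proof}
Under $\PP_\bk$ the variables $|X_i|^2/L_i$ are independent and Gamma distributed with shapes $k_i+1$. Let $\Delta_iW$ and $\Delta_iB$ be the increments over $[s_{i-1}-a,s_i-a]$. Define $k_i$ as the Poisson$(L_i)$ quantile transform of $\Delta_iW/\sqrt{L_i}$. Then define $|X_i|^2/L_i$ as the Gamma$(k_i+1)$ quantile transform of $\Delta_iB/\sqrt{L_i}$. Thus $\bk$ has law $\pi$, and given $W$ the $R_{s_i}$ have their joint law under $\PP_\bk$.

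Call a path \emph{regular} if, for every $i$, it oscillates by at most $\sqrt{L_i}\log b$ on the $i$th interval. A Brownian path is regular with probability $1-O(b^{-10})$. If both paths are regular, Lemma \ref{lem:KMT} gives $k_i=L_i+\Delta_iW+O(\log^2b)\le2b$, and then
\[
\frac{|X_i|^2}{L_i}=L_i+\Delta_iW+\Delta_iB+O(\log^2b),\qquad 2[X_i]-2L_i=\Delta_iW+\Delta_iB+O(\log^2b).
\]
Hence $R_{s_i}=W_r+B_r+O(s_i^{1/3}\log^2b)$ whenever $s_{i-1}\le a+r\le s_i$. The error is $o(s_i^{3/8})$, because $\log^2b\le a^{1/50}$.

For regular paths, it follows that the event in \eqref{eq:low} holds if $W_r+B_r\le\frac14a^{2/5}-2r^{2/5}$ for all $r\le b$. Similarly, the event in \eqref{eq:high} implies that $W_r+B_r\le4a+2r^{2/5}$ for all $r\le b/2$. Proposition \ref{prop:MM} now gives both bounds outside a set of paths $W$ of probability $o(1)$.
\end{proof}

\subsection{Passing to the primes}
The sum of $1/p$ over the layers in the $i$th block is $L_i'=L_i+O(1/y_a)$, and $\E|X_i(\xi)|^{2k}\le k!\,L_i'^k$. Therefore $\|F_\bk(\xi)\|_2^2\le\pi(\bk)\exp(O(\sum_ik_i/y_a))$, and so
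\begin{equation}\label{eq:norms}
\sum_\bk w_\bk\|F_\bk(\xi)\|_2^2\le\sum_\bk w_\bk\pi(\bk)+e^{-b}\qquad(0\le w_\bk\le1).
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $0\le U\le1$ be a $b^2$-Lipschitz function of $(|X_1|,\dots,|X_I|)$, supported where $\max_i|X_i|\le2b$. Let $Q=\sum_{\bk\in\cK}c_\bk F_\bk$ with $|c_\bk|\le b$. Then
\begin{gather}
\Big\|\Pi\big((UQ)(\xi)\big)-\sum_{\bk\in\cK}c_\bk(\E_\bk U)F_\bk(\xi)\Big\|_2\le e^{-b},\label{eq:T1}\\
\E\,U(\xi)|Q(\xi)|^2\le\sum_{\bk\in\cK}|c_\bk|^2\pi(\bk)\,\E_\bk U+O(b^2e^{-b}).\label{eq:T2}
\end{gather}
\end{lemma}

\begin{proof}
Pairing \eqref{eq:T1} with $Q(\xi)$ and using \eqref{eq:norms} gives \eqref{eq:T2}, so it suffices to prove \eqref{eq:T1}. For a function $H$ of $X\in\mathbb C^I$, let $H^+$ be its orthogonal projection onto the entire functions in the Gaussian model. By \eqref{eq:radial}, the sum in \eqref{eq:T1} is $(UQ)^+(\xi)$.

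Replace $U$ by its convolution on $\mathbb C^I$ with an isotropic Gaussian of width $e^{-2b}$. The new function is radial, and both terms in \eqref{eq:T1} change by $b^{O(1)}e^{-2b}$. Now apply Fourier inversion to $U$, and Cauchy's formula on the unit circle to each $X_i^{k_i}/k_i!$. This writes $UQ$ as an integral of the functions
\[
H=\prod_i\exp(\alpha_iX_i+\beta_i\overline{X_i}),\qquad \alpha_i=\zeta_i+\omega_i,\quad\beta_i=-\overline{\omega_i},\quad|\zeta_i|=1,\quad\omega\in\mathbb C^I,
\]
against a complex measure $\lambda$ with $\int(1+|\omega|)^3d|\lambda|\le e^{O(b^2)}$. A Gaussian computation gives $H^+=\prod_i\exp(\alpha_i\beta_iL_i+\alpha_iX_i)$. Since $\log y_a\ge b^3$, it is enough to show that
\begin{equation}\label{eq:expo}
\|\Pi(H(\xi))-H^+(\xi)\|_2\le e^{O(b)}(1+|\omega|)^3y_a^{-3/10}.
\end{equation}

By \eqref{eq:subg} both terms have norm $e^{O(b)}$, because $|H|=\prod_i|e^{\zeta_iX_i}|$ and $2\Re(\alpha_i\beta_i)L_i+|\alpha_i|^2L_i'\le O(L_i)$. So we may assume that $|\omega|\le y_a^{1/10}$. We may then replace $L_i$ by $L_i'$ in $H^+$, with an acceptable error. Both terms are now products over primes, with respective factors
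\[
\Pi\exp\Big(\frac{\alpha f(p)+\beta\overline{f(p)}}{\sqrt p}\Big)\qquad\text{and}\qquad\exp\Big(\frac{\alpha\beta}p+\frac{\alpha f(p)}{\sqrt p}\Big).
\]
Each factor has $L^2$ norm at most $e^{O(1/p)}$. By Taylor's theorem, each equals
\[
1+\frac{\alpha f(p)}{\sqrt p}+\frac{\alpha^2f(p)^2}{2p}+\frac{\alpha\beta}p
\]
up to an error $O((1+|\omega|)^3p^{-3/2})$ in $L^2$. Exchanging the factors one at a time proves \eqref{eq:expo}.
\end{proof}

\subsection{A test function}
Fix a smooth $\chi:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$.

\begin{prop}\label{prop:test}
There is a smooth, compactly supported $\Phi:\mathbb C^{b-a}\to\mathbb C$ with the following properties.
\begin{itemize}
\item[(I)] $\|\Pi(\Phi(\xi))-F(\xi)\|_2=o(1)$.
\item[(II)] $\E|\Phi(\xi)|^2\le b^{\gamma+o(1)}$.
\item[(III)] For $a<s\le b$, all $x_{a+1},\dots,x_s\in\mathbb C$, and every real partial derivative $D$ of order at most two,
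\[
\E|D\Phi(x_{a+1},\dots,x_s,\xi_{s+1},\dots,\xi_b)|^2\le b^{O(1)}e^{s-a+h(s)}.
\]
\end{itemize}
\end{prop}

\begin{proof}
Take $\Phi=UU'Q$, where
\[
U=\prod_{i=1}^I\chi\big(R_{s_i}-h(s_i)+s_i^{3/8}\big),\qquad U'=\prod_{a<s\le b}\chi\big(R_s-h(s)\big),\qquad Q=\sum_{\bk\in\cK}\frac{F_\bk}{\E_\bk U}.
\]
By \eqref{eq:low} and Theorem \ref{thm:C} we have $1/\E_\bk U\le b^{\gamma+o(1)}\le b$. Lemma \ref{lem:transfer} and \eqref{eq:norms} show that $UQ$ satisfies (I) and (II).

To obtain the same for $\Phi$, we show that the radial event $\mathcal E=\{U\ne0,\ U'\ne1\}$ is negligible. For $s_{i-1}<s\le s_i$, put $\theta=(s-s_{i-1})/L_i$ and $d_s=\sum_{s_{i-1}<j\le s}x_j-\theta X_i$. Then
\[
R_s\le(1-\theta)R_{s_{i-1}}+\theta R_{s_i}+2|d_s|+2 .
\]
The function $h$ varies by $O(s_i^{1/15})$ on the block, and $R_a\le h(a)-a^{3/8}$. Hence on $\mathcal E$ we have $|d_s|\ge\frac13s_i^{3/8}$ for some $s$. The coefficients of the linear form $d_s$ have modulus at most one and sum to zero, so \eqref{eq:subg} and \eqref{eq:layers} give
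\[
\E|F(\xi)|^2e^{2\Re\lambda d_s(\xi)}\ll e^{|\lambda|^2L_i}\qquad(|\lambda|\le1).
\]
Take $\lambda$ to be $s_i^{-1/3}$ times each fourth root of unity, and use \eqref{eq:radial}. We get
\[
\E\,1_{\mathcal E}|Q(\xi)|^2\le b^2\,\E\,1_{\mathcal E}|F(\xi)|^2\ll b^3\exp(-\tfrac13a^{1/24})=o(1).
\]
This proves (I) and (II).

For (III), the derivatives of $UU'$ of order at most two are bounded by $b^{O(1)}$, and they vanish unless $R_s\le h(s)+1$. Each derivative of $Q$ has the form $\sum c_\bk F_\bk$ with $|c_\bk|\le b$. Let $s$ lie in the $i$th block. Use orthogonality in the later blocks, the triangle inequality in the first $i$ blocks, and then \eqref{eq:abs} for $\xi_{s+1}+\dots+\xi_{s_i}$. This gives
\[
\E\Big|\sum_\bk c_\bk F_\bk\Big|^2\ll b^2\,\E\exp\Big(2\sum_{l\le i}|X_l|-(s_i-a)\Big)\ll b^3e^{R_s+s-a},
\]
where the expectation is over $\xi_{s+1},\dots,\xi_b$. Property (III) follows.
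\end{proof}

\section{Proof of Theorem \ref{thm:A}: Almost sure lower bound}

We prove a localized statement.

\begin{theorem}\label{thm:local}
Fix $\delta,\eps>0$. If $\sum_{n\le N,\,n\in\cA}1/n\ge\delta\log N$, then with probability $1-o(1)$ as $N\to\infty$, uniformly in $\cA$,
\[
\max_{\exp(\sqrt{\log N})\le x\le N}\frac{|S_\cA(x)|}{\sqrt x}\ge(\log\log N)^{\kappa-4\eps}.
\]
\end{theorem}

Theorem \ref{thm:A} follows, since almost surely infinitely many of a sequence of events occur if their probabilities tend to one. We may assume that $\eps$ is small. From now on constants may depend on $\delta$ and $\eps$, and we put
\[
t=\log\log N,\qquad T=\exp(\sqrt{\log t})=t^{o(1)}.
\]

\subsection{Choice of primes and scales}
Let $\eta>0$ be small in terms of $\delta$. The integers $n\le N$ that are $N^\eta$-smooth, or have a square divisor exceeding $\eta^{-2}$, or exceed $N/e$, have reciprocal sum $O(\eta\log N)$. Every other $n\le N$ has $\nu(n)\gg1$. It also has between $1$ and $1/\eta$ prime factors above $N^\eta$, none of them repeated. If $\cP$ is a uniformly random set of primes in $(N^\eta,N]$, then exactly one of these factors lies in $\cP$ with probability at least $2^{-1/\eta}$.

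Let $\cA'$ be the set of $n\in\cA$ with exactly one prime factor in $\cP$, counted with multiplicity. By the above we can fix $\cP$ so that the function
\[
w(u)=T\sum_{\substack{n\in\cA'\\u<\log n\le u+1/T}}\frac{\nu(n)}n
\]
has integral $\gg\log N$ over $[\sqrt{\log N},\log N-1]$. It is bounded on this interval. Hence the interval contains a set $\mathcal U$ of $\lfloor e^{t/10}\rfloor$ points, at mutual distance at least $\sqrt{\log N}=e^{t/2}$, on which $w(u)\gg1$.

Let $\cQ$ be the set of all primes outside $\cP$, with layers as in Section \ref{sec:layers}. For $u\in\mathcal U$ define $\bA(u)=(A_P(u))_{P\in\cP}$ by
\[
A_P(u)=\sqrt T\sum_{\substack{mP\in\cA'\\u<\log(mP)\le u+1/T}}\frac{f(m)}{\sqrt{mP}}.
\]
This is a polynomial in the $f(p)$ with $p\in\cQ$, and $\E\|\bA(u)\|^2\ll1$.

\subsection{The test vectors}
Let $J$ be least with $y_J\ge N$, so that $J=t+O(1)$. Put $b_4=J$ and $b_{\ell-1}=\lceil(\log b_\ell)^{100}\rceil$ for $\ell=4,3,2,1$. Then $b_3=t^{o(1)}$ and $b_1=o(\log\log t)$. For $1\le\ell\le4$ let $\Phi_\ell$ be given by Proposition \ref{prop:test} with $b=b_\ell$, and put
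\[
\Phi_0=\prod_{j\le b_0}e^{x_j-1/2}\chi(|x_j|^2-b_0^2),\qquad G=\prod_{\ell=0}^4\Phi_\ell(\xi).
\]
By \eqref{eq:subg}, removing the cutoffs changes $\Phi_0(\xi)$ by $o(1)$ in $L^2$. The five factors of $G$ involve disjoint sets of primes, so (I) and (II) give
\begin{equation}\label{eq:G}
\big\|\Pi G-e^{-J/2}e^{\xi_1+\dots+\xi_J}\big\|_2=o(1),\qquad\E|G|^2\le t^{\gamma+o(1)}.
\end{equation}

Let $b_1\le s\le J$, and let $\ell$ satisfy $b_{\ell-1}<s\le b_\ell$. Let $\mathcal L_s$ be the $L^2$ space of the variables $f(p)$ in the layers $s+1,\dots,J$. Define $\Phi^{[s]}:\mathbb C^s\to\mathcal L_s$ by
\[
\Phi^{[s]}(x_1,\dots,x_s)=(\Phi_0\cdots\Phi_\ell)(x_1,\dots,x_s,\xi_{s+1},\dots,\xi_{b_\ell})\prod_{\ell'>\ell}\Pi(\Phi_{\ell'}(\xi)).
\]
We claim that, for all $x$ and all derivatives $D$ of order at most two,
\begin{equation}\label{eq:M}
\|D\Phi^{[s]}(x)\|^2\le M_s:=\exp\big(s-\tfrac13s^{2/5}\big).
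\end{equation}
The projected factors have norm $O(1)$, and $\Phi_0$ contributes $e^{O(b_0^2)}=\exp(o(b_1^{2/5}))$. By (III) at the ends of the ranges, the factors $\Phi_0,\dots,\Phi_m$ together contribute at most $\exp(b_m-(1-o(1))b_m^{2/5})$ for $m\ge1$. This settles $s=b_1$. For $\ell\ge2$, take $m=\ell-1$ and apply (III) to $\Phi_\ell$. As $\log b_\ell\le b_{\ell-1}^{1/100}$, the total is at most $\exp(s+(\frac12+o(1))b_{\ell-1}^{2/5}-s^{2/5})$. This proves \eqref{eq:M}.

Fix a smooth $\psi$, supported in $[-1,2]$ and equal to $1$ on $[0,1]$, and write $\psi(v)=\int\check\psi(\tau)e^{i\tau v}d\tau$. For a function $g(\tau)$ put
\[
g_v=\frac1T\int g(\tau)e^{-i\tau v}\check\psi(\tau/T)\,d\tau,\qquad \mathcal S_ug=\Big(\sqrt{\frac{T\log N}P}\;g_{u-\log P}\Big)_{P\in\cP}.
\]
By the Brun--Titchmarsh inequality,
\begin{equation}\label{eq:BT}
\sum_{P\in\cP,\ v<\log P\le v+1/T}\frac1P\ll\frac1{T\log N}\qquad(v\in\mathbb R).
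\end{equation}
On an interval of length $1/T$, the supremum of $|g_v|^2$ is $\ll T\int(|g_v|^2+T^{-2}|\partial_vg_v|^2)\,dv$. Together with Plancherel's theorem, these facts give
\begin{equation}\label{eq:sample}
\|\mathcal S_ug\|^2\ll\int|g(\tau)|^2d\mu(\tau),
\end{equation}
with $\mu$ as in Lemma \ref{lem:mean}. The same holds for $g$ with values in a Hilbert space.

Our test vectors are $\bG(u)=\mathcal S_ug$, where $g(\tau)=G(f^\tau)$. For this choice, $g_v$ is obtained from $G$ by multiplying each monomial of degree $d$ by $\psi(T(d-v))$.

\subsection{Correlation with the test vectors}

\begin{prop}\label{prop:corr}
There is a constant $c>0$ such that, uniformly for $u\in\mathcal U$, we have $\Re\langle\bA(u),\bG(u)\rangle\ge c$ with probability $1-o(1)$.
\end{prop}

\begin{proof}
Let $Y=\langle\bA(u),\bG(u)\rangle$ and $\widehat G(m)=\E\,G\overline{f(m)}$. Then
\[
\E Y=T\sqrt{\log N}\sum_{P\in\cP}\ \sum_{\substack{mP\in\cA'\\u<\log(mP)\le u+1/T}}\frac{\overline{\widehat G(m)}}{P\sqrt m}.
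\]
Write $\widehat G(m)=e^{-J/2}\nu(m)/\sqrt m+e_m$, so that $\sum|e_m|^2=o(1)$ by \eqref{eq:G}. The main term contributes $e^{-J/2}\sqrt{\log N}\,w(u)\gg1$. By \eqref{eq:BT} and Cauchy--Schwarz, the rest is $\ll(\log N)^{-1/2}\sum_{m\le N}|e_m|/\sqrt m=o(1)$. It remains to show that $Y$ has variance $o(1)$.

For $b_1\le s\le J$ put $Y_s=\E[Y\mid\cF_s]$. Regard $A=\bA(u)$ as a polynomial in the variables of the first $s$ layers, with values in $\ell^2(\cP)\otimes\mathcal L_s$. Let $G^{[s]}=\Phi^{[s]}(\xi_1,\dots,\xi_s)$, and let $H$ be the image of $\tau\mapsto G^{[s]}(f^\tau)$ under $\mathcal S_u$. The projections in the definition of $\Phi^{[s]}$ fix $A$ and commute with $f\mapsto f^\tau$. Hence $Y_s=\langle A,H\rangle$ in $\ell^2(\cP)\otimes\mathcal L_s$.

For $p\in\cQ_j$ with $j\le s$, Taylor's theorem and \eqref{eq:M} give
\[
\nabla_p\big(\Phi^{[s]}(\xi(f^\tau))\big)=p^{-1/2+i\tau}\,\partial_j\Phi^{[s]}+\epsilon_p\,p^{-1/2-i\tau}\,\bar\partial_j\Phi^{[s]}+O\Big(\frac{\sqrt{M_s}}p\Big).
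\]
Here the derivatives are evaluated at $\xi(f^\tau)$, and $\epsilon_p$ has modulus one and does not depend on $\tau$. In the later layers, the map $f\mapsto f^\tau$ acts unitarily on $\mathcal L_s$, so it does not affect norms. Apply \eqref{eq:sample}, then Cauchy--Schwarz over $j$, and then Lemma \ref{lem:mean}. For all $f$, $f'$ and $(c_p)$ we obtain
\[
\Big\|\sum_pc_p\nabla_pH\Big\|^2\ll sM_s\sum_p\frac{|c_p|^2}{\log p}.
\]
By duality, $\sum_p|\langle A,\nabla_pH\rangle|^2\log p\ll sM_s\|A\|^2$. So by Lemma \ref{lem:dbar} the coefficients of $Y_s$ satisfy
\begin{equation}\label{eq:key}
\sum_{(m,n)=1}|c_s(m,n)|^2\log n\ll sM_s .
\end{equation}

Every monomial of $Y$ has $|\log(m/n)|\le2/T$. Hence $n\gg T$ for each non-constant monomial. A monomial of $Y_s-Y_{s-1}$ involves a prime of $\cQ_s$, so it also has $\log n\gg e^s$. Therefore \eqref{eq:key} gives
\[
\E|Y-\E Y|^2\ll\frac{b_1M_{b_1}}{\log T}+\sum_{s>b_1}s\exp(-\tfrac13s^{2/5})=o(1),
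\]
since $b_1\to\infty$ and $b_1=o(\log\log t)$.
\end{proof}

\subsection{Approximate orthogonality}

\begin{prop}\label{prop:orth}
With probability $1-o(1)$, for all distinct $u,u'\in\mathcal U$,
\[
\|\bG(u)\|^2\ll t^{\gamma+\eps}\qquad\text{and}\qquad|\langle\bG(u),\bG(u')\rangle|\le t^{-10}.
\]
\end{prop}

\begin{proof}
Let $s_*=\lfloor t/10\rfloor$. For $s\ge s_*$ we have $s>b_3$, so $G^{[s]}=G$. Consider the martingales
\[
\mathcal N_s=\E\Big[\int|G(f^\tau)|^2d\mu\ \Big|\ \cF_s\Big]=\int\|\Phi^{[s]}(\xi(f^\tau))\|^2d\mu,\qquad C_s=\E\big[\langle\bG(u),\bG(u')\rangle\mid\cF_s\big].
\]
By \eqref{eq:G} we have $\E\mathcal N_s\le t^{\gamma+o(1)}$. The first assertion follows from \eqref{eq:sample} and Markov's inequality for $\mathcal N_J$. As $\gamma<1$, the event $\mathcal E=\{\mathcal N_{s_*}\le t\}$ also has probability $1-o(1)$.

We first bound $C_{s_*}$. Its monomials have degree $u-u'+O(1)$. Writing a dot for the derivative along $f\mapsto f^\tau$, we therefore have $\|C_{s_*}\|_2\ll e^{-t/2}\|\dot C_{s_*}\|_2$. By \eqref{eq:layers}, $\|\dot\xi_j\|_2\ll e^j$. The chain rule, \eqref{eq:M} and \eqref{eq:sample} then give
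\[
\|\dot C_{s_*}\|_2\ll M_{s_*}\sum_{j\le s_*}e^j\ll e^{t/5}.
\]
Thus $\PP(|C_{s_*}|>t^{-11})\le e^{-t/2}$.

Now let $s>s_*$. Differentiate $\Phi^{[s]}(\xi(f^\tau))$ in a unit direction in the angles $(\arg f(p))_{p\in\cQ_s}$. By \eqref{eq:M} and Lemma \ref{lem:mean}, the result has $L^2(\mu)$ norm $\ll(e^{-s}M_s)^{1/2}\le\sigma:=\exp(-t^{1/3})$. So the gradients with respect to these angles satisfy
\[
|\nabla\mathcal N_s|+|\nabla C_s|\ll\sigma\sqrt{\mathcal N_s}.
\]
Let $K=\max_{s_*\le s\le J}\|1_{\mathcal E}\mathcal N_s\|_t$, which is finite. Apply Lemma \ref{lem:pisier} with $q=t$, conditionally on $\cF_{s-1}$, and sum over $s$. This gives $K\le t+O(t^{3/2}\sigma\sqrt K)$, whence $K\le2t$. It then gives $\|1_{\mathcal E}(C_J-C_{s_*})\|_t\ll t^2\sigma$. By Markov's inequality,
\[
\PP\big(\mathcal E\text{ and }|C_J-C_{s_*}|>t^{-11}\big)\le e^{-t}.
\]
A union bound over the at most $e^{t/5}$ pairs completes the proof.
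\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}
By Cauchy--Schwarz, $\E|\sum a_mf(m)|^4\le(\sum d(m)|a_m|^2)^2$, where $d$ is the divisor function. Hence $\sum_P\E|A_P(u)|^4\ll N^{-\eta/2}$. Call $u\in\mathcal U$ \emph{good} if
\[
\Re\langle\bA(u),\bG(u)\rangle\ge c,\qquad\|\bA(u)\|\le t,\qquad\max_P|A_P(u)|\le t^{-2}.
\]
Each $u$ is good with probability $1-o(1)$. So with probability $1-o(1)$, at least half of the points are good and the conclusion of Proposition \ref{prop:orth} holds. Fix values of $(f(p))_{p\in\cQ}$ for which this happens.

Let $\rho=t^{-\gamma/2-\eps}$, so that $\rho\|\bG(u)\|=o(1)$. Suppose that $u_1,\dots,u_m$ are good and $\|\bA(u_i)-\bA(u_1)\|\le\rho$ for all $i$. Then
\[
\frac{cm}2\le\Re\Big\langle\bA(u_1),\sum_{i\le m}\bG(u_i)\Big\rangle\le t\,(mt^2+m^2t^{-10})^{1/2},
\]
so $m\ll t^4$. A greedy selection therefore yields at least $e^{t/11}$ good points whose vectors $\bA(u)$ are $\rho$-separated. Note that $\rho\sqrt t=t^{\kappa-\eps}$. By Lemma \ref{lem:sudakov}, with probability $1-o(1)$ over $(f(P))_{P\in\cP}$, some $u\in\mathcal U$ satisfies
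\begin{equation}\label{eq:linear}
\Big|\sum_{P\in\cP}f(P)A_P(u)\Big|\ge t^{\kappa-2\eps}.
\end{equation}

Finally, multiply all $f(P)$ with $P\in\cP$ by one further independent Steinhaus variable $\zeta$. This does not change the law of $f$. The sum
\[
\Sigma(u)=\sqrt T\sum_{\substack{n\in\cA\\u<\log n\le u+1/T}}\frac{f(n)}{\sqrt n}
\]
becomes a polynomial in $\zeta$ of degree at most $1/\eta$, whose linear coefficient is the sum in \eqref{eq:linear}. Factoring shows that a polynomial of degree at most $d$, with a coefficient of modulus at least one, is smaller than $\lambda$ on a proportion $O_d(\lambda^{1/d})$ of the unit circle. Hence $\max_{u\in\mathcal U}|\Sigma(u)|\ge t^{\kappa-3\eps}$ with probability $1-o(1)$. By partial summation,
\[
|\Sigma(u)|\ll\sqrt T\max_{e^u\le x\le e^{u+1}}\frac{|S_\cA(x)|}{\sqrt x}.
\]
Since $T=t^{o(1)}$, the theorem follows. \qed

\section{Proof of Theorem \ref{thm:B}: An extremal set}

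Now $\cQ$ is the set of all primes, $b$ runs over the large powers of two, and $N_b=\exp(e^{2b})$. We use the notation of Section \ref{sec:frame}. Let $k_i(n)$ be the number of prime factors of $n$ in $(y_{s_{i-1}},y_{s_i}]$, counted with multiplicity, and define
\[
\cA_b=\{n:(k_1(n),\dots,k_I(n))\in\cK_b\},\qquad\cA=\bigcup_b\big(\cA_b\cap(N_b,N_{2b}]\big).
\]

If $x\ge N_b$ then $\log x/\log y_b\to\infty$. By the Kubilius model \cite[Chapter 3]{Elliott}, the exponents of the primes $p\le y_b$ in a uniformly random $n\le x$ are within $o(1)$ in total variation of independent geometric variables. Coupling these with Poisson variables of mean $1/p$ costs $O(p^{-2})$ for each $p>y_a$. So the law of $(k_i(n))_i$ is within $o(1)$ of $\pi$. Thus $\cA_b$ contains $(1-o(1))x$ integers up to $x$, uniformly for $x\ge N_b$, and $\cA$ has density one.

Fix a small $\eps>0$. For $N_b<x\le N_{2b}$ we have
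\[
S_\cA(x)=S_{\cA_b}(x)-S_{\cA_b}(N_b)+S_{\cA_{b/2}}(N_b)+O(N_{b/2}),
\]
and $N_{b/2}\le\sqrt x$. By the Borel--Cantelli lemma it suffices to prove that, with probability $1-O(b^{-\eps/2})$,
\begin{equation}\label{eq:goal}
\max_{N_b\le x\le N_{2b}}\frac{|S_{\cA_b}(x)|}{\sqrt x}\ll b^{\kappa+3\eps}.
\end{equation}

\subsection{The mean square on the critical line}
Let $\Psi(z,y)$ be the sum of $f(n)$ over the $y$-smooth $n\le z$ in $\cA_b$, and let $D_y$ be the corresponding Dirichlet series. By Parseval's identity,
\[
Z(y):=\prod_{p\le y}\Big(1-\frac1p\Big)\int_1^\infty|\Psi(z,y)|^2\frac{dz}{z^2}=\frac1{2\pi}\prod_{p\le y}\Big(1-\frac1p\Big)\int_{\mathbb R}\frac{|D_y(\frac12-i\tau)|^2}{\frac14+\tau^2}\,d\tau .
\]

\begin{lemma}\label{lem:energy}
We have $Z(y_b)\le b^{-\gamma+\eps}$ with probability $1-O(b^{-\eps/2})$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the event that $R_{s_i}(\xi(f^\tau))\le2a+s_i^{2/5}$ for all $i$ and all $|\tau|\le b$. Fix $i\ge1$ and put $g(\tau)=\exp R_{s_i}(\xi(f^\tau))$. Then
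\[
\sup_{|\tau|\le b}g\le\int_{-b}^b(g+|g'|)\,d\tau,\qquad|g'|\le2g\sum_{l\le i}|\dot X_l|.
\]
By \eqref{eq:abs} we have $\|g(\tau)\|_{1+1/b}\le b^{O(i)}e^{a-s_i}$. By \eqref{eq:subg} we have $\|\dot X_l\|_{b+1}\ll be^{s_i}$. H\"older's inequality gives $\E\sup g\le b^{O(i)}e^a$. Since $i\log b=o(s_i^{2/5})$, Markov's inequality and a union bound show that $\mathcal E$ fails with probability at most $be^{-a}$.

Let $Q=\sum_{\bk\in\cK_b}F_\bk$ and $U=\prod_i\chi(R_{s_i}-2a-s_i^{2/5})$. We can write
\[
D_{y_b}(\tfrac12)=e^{(b-a)/2}\,\big(Q(\xi)+Q'\big)\prod_{p\le y_a}\Big(1-\frac{f(p)}{\sqrt p}\Big)^{-1}.
\]
Here $Q'$ has coefficients of size at most $e^{-(b-a)/2}/\sqrt n$, supported on the non-squarefree $n$ composed of primes in $(y_a,y_b]$. So $\|Q'\|_2^2\ll1/y_a$. Replacing $f$ by $f^\tau$ gives $D_{y_b}(\frac12-i\tau)$.

The product over $p\le y_a$ has mean square $\asymp e^a$ and is independent of $U$, $Q$ and $Q'$. On $\mathcal E$ we have $U(\xi(f^\tau))=1$ for $|\tau|\le b$, and the range $|\tau|>b$ contributes $O(1/b)$ to $\E Z(y_b)$. Therefore, by \eqref{eq:T2}, \eqref{eq:high} and Theorem \ref{thm:C},
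\[
\E\,1_{\mathcal E}Z(y_b)\ll\E\,U(\xi)|Q(\xi)|^2+\frac1b\le b^{-\gamma+o(1)}.
\]
Markov's inequality finishes the proof.
\end{proof}

Membership of $\cA_b$ depends only on the $y_b$-smooth part of an integer. So for $y\ge y_b$ the series $D_y$ is $D_{y_b}$ times the Euler factors at $y_b<p\le y$, and $Z(y)$ is a non-negative martingale. By Lemma \ref{lem:energy} and the maximal inequality conditionally on $\cF_b$, we have $\sup_{y\ge y_b}Z(y)\le b^{-\gamma+2\eps}$ with probability $1-O(b^{-\eps/2})$.

For $b<j\le5b$ put
\[
Z_j^*=e^{-j}\int_1^\infty\sup_{y_{j-1}\le y\le y_j}|\Psi(z,y)|^2\frac{dz}{z^2}.
\]
Doob's inequality holds in $L^{2q}$ for martingales with values in $L^2(dz/z^2)$, with the supremum taken pointwise in $z$ \cite[Theorem 3.2.7]{HNVW}. Also, the Euler product over a single layer has bounded moments of every order. Combining these facts with Minkowski's inequality in $\tau$, we get for fixed $q>1$
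\[
\E[(Z_j^*)^q\mid\cF_{j-1}]\ll_q\E[Z(y_j)^q\mid\cF_{j-1}]\ll_qZ(y_{j-1})^q .
\]
With $q=2/\eps$ this gives $\PP(Z_j^*>b^\eps Z(y_{j-1}))\ll b^{-2}$. Hence, with probability $1-O(b^{-\eps/2})$,
\begin{equation}\label{eq:Zstar}
\max_{b<j\le5b}Z_j^*\le b^{-\gamma+3\eps}.
\end{equation}

\subsection{Almost sure upper bound}
Cover $[N_b,N_{2b}]$ by $O(e^{28b})$ test points in geometric progression with ratio $1+e^{-24b}$. The slow variation estimate of \cite[Section 4.3]{Shala}, which holds for any set, gives
\[
\PP\Big(\max_{x<x'\le x''}|S_{\cA_b}(x')-S_{\cA_b}(x)|\ge\lambda\Big)\ll\frac1{\lambda^4}\Big(\sum_{x<n\le x''}d_3(n)\Big)^2 .
\]
For consecutive test points and $\lambda=\sqrt x$, this is $\ll e^{-48b}(\log x)^4\ll e^{-32b}$. Since $\kappa>0$, it remains to prove \eqref{eq:goal} at the test points.

Fix a test point $x$ and let $w=x^{1/b^2}$, so that $w>y_b$. There are $O(xe^{-b^2/2})$ integers $n\le x$ that are $w$-smooth or divisible by the square of their largest prime factor \cite[Chapter III.5]{Tenenbaum}. By Chebyshev's inequality, they contribute at most $\sqrt x$ outside an event of probability $O(e^{-b^2/2})$. The rest of the sum is a martingale, and it and its quadratic variation are
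\[
M(x)=\sum_{w<p\le x}f(p)\Psi(x/p,p-1),\qquad V(x)=\sum_{w<p\le x}|\Psi(x/p,p-1)|^2 .
\]

Let $\delta=e^{-40b}$, and compare $\Psi(x/p,p-1)$ with $\Psi(z,p-1)$ for $x/p\le z\le(1+\delta)x/p$. This gives $V(x)\le2V_1(x)+2V_2(x)$, where $V_2\ge0$ and
\[
V_1(x)=\sum_{w<p\le x}\frac p{\delta x}\int_{x/p}^{(1+\delta)x/p}|\Psi(z,p-1)|^2dz,\qquad\E V_2(x)\le\sum_{x<n\le(1+\delta)x}\ \sum_{p\mid n}1\ll xe^{-36b}.
\]
So $V_2(x)\le x/b$ at all test points, with probability $1-O(e^{-b})$. By the Brun--Titchmarsh inequality, for each layer meeting $(w,x]$,
\[
\sum_{\substack{p\in\cQ_j\\x/z\le p\le(1+\delta)x/z}}\frac p{\delta x}\ll\frac x{z^2e^j}.
\]
There are $O(\log b)$ such layers, and all have $b<j\le5b$. Hence $V_1(x)\ll x(\log b)\max_jZ_j^*$. By \eqref{eq:Zstar}, with probability $1-O(b^{-\eps/2})$ we have $V(x)\le xb^{-\gamma+4\eps}$ at every test point.

Finally, applying \eqref{eq:subg} one prime at a time shows that $\E\exp(2\Re\theta M(x)-|\theta|^2V(x))\le1$ for all $\theta\in\mathbb C$. It follows that $\PP(|M(x)|\ge\lambda,\ V(x)\le v)\le4e^{-\lambda^2/(2v)}$. Since $2\kappa+\gamma=1$,
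\[
\PP\big(|M(x)|\ge\sqrt x\,b^{\kappa+3\eps},\ V(x)\le xb^{-\gamma+4\eps}\big)\le4\exp\big(-\tfrac12b^{1+2\eps}\big).
\]
A union bound over the $O(e^{28b})$ test points proves \eqref{eq:goal}, and with it Theorem \ref{thm:B}. \qed

\end{document}
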